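# Weyl's law and the trace formula at arbitrary critical energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the spectrum of a semiclassical operator at an energy where the symbol has arbitrary critical points. First, for every symbol with bounded Hessian, the counting function lies between the Weyl volumes at the energies $E\pm Ch$. There is no remainder term, so every eigenvalue is within $O(h)$ of the value predicted by Weyl's law. Second, the trace of the propagator satisfies a formula of Kirillov type, with no hypothesis on the critical set. Third, for analytic symbols we obtain a complete small-time trace expansion at every energy. For arbitrary test functions we compute the limiting distribution of eigenvalues and eigenfunctions on the scale $h$.

## 1. Introduction

Write $z=(x,\xi)\in\mathbb R^{2n}$ and $\langle s\rangle=(1+|s|^2)^{1/2}$, and let $|\Omega|$ be Lebesgue measure. The Hamilton field of $p$ is $J\nabla p=(\partial_\xi p,-\partial_xp)$, with flow $\Phi_t$. The $h$-Weyl quantization of $a$ is $a^w$, and $\hat\varphi(t)=\int e^{-its}\varphi(s)\,ds$. For a self-adjoint operator $P$ and a real function $p$ put
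$$N(P,E)=\operatorname{rank}\mathbf 1_{(-\infty,E)}(P),\qquad W_p(E)=(2\pi h)^{-n}|\{p<E\}|.$$
Both may be infinite.

### 1.1. Previous results

Let $P$ have principal symbol $p$ and eigenvalues $\lambda_j$. If $E$ is a regular value of $p$, then $N(P,E)=W_p(E)+O(h^{1-n})$ [HR]. The sums $\sum_j\varphi((\lambda_j-E)/h)$ are then governed by the periodic orbits [DG, PR, PU].

At critical energies the trace formula has been obtained one class of singularities at a time. Brummelhuis, Paul and Uribe [BPU] treated Morse–Bott critical sets for small times. Khuat-Duy [KD] and Camus [C2] treated longer times. Camus also handled several classes of isolated degenerate critical points with a homogeneous leading term [C3], among them a degenerate maximum of a potential [C1]. Concentration of eigenfunctions was studied in such cases in [CP, BPU, C4]. See [Ko, §2] for a recent survey.

For unrestricted critical sets, the known results are upper bounds on the Weyl remainder. Approximate spectral projections [TS, Hö] give the bound $Ch^{-n}|\{|p-E|\le h^\mu\}|$ for $\mu<2/3$. The best general bound I know is Zielinski's ([Z1, Theorem 1.1], [Z2]). For elliptic differential operators with $C^{2+\delta}$ coefficients and $n\ge3$, it states that
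$$|N(P,E)-W_p(E)|\le C_\varepsilon h^{-n}\Big(h+\sup_{|E'-E|\le h^{1-\varepsilon}}|\{|p-E'|\le h\}|\Big).\tag{1}$$
For Schrödinger operators with $n\geq3$, the remainder $O(h^{1-n})$ is known at all energies, even for rough potentials [Iv, Mi]. Fefferman and Phong [FP] describe the counting function of a nonnegative symbol up to multiplicative constants. Camper and Guan [CG] show that Toeplitz eigenvalues converge uniformly, without a rate, to the rearrangement of the symbol.

### 1.2. Weyl's law without remainder

Let $G_h(z)=(\pi h)^{-n}e^{-|z|^2/h}$, and let $T_p=(p*G_h)^w$ be the anti-Wick (Toeplitz) quantization of $p$.

**Theorem 1.** *There is a constant $C_n$, depending only on $n$, with the following property. If $p:\mathbb R^{2n}\to\mathbb R$ has an $M$-Lipschitz gradient, $M>0$, then for all $h>0$ and all $E\in\mathbb R$,*
$$W_p(E-C_nMh)\le N(T_p,E)\le W_p(E+C_nMh).\tag{2}$$

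In particular, if $p$ is bounded below, every min–max value of $T_p$ satisfies
$$\big|\lambda_j-\inf\{E:W_p(E)\ge j\}\big|\le C_nMh .$$
The order of the shift is optimal. For $p=|z|^2/2$ the lowest eigenvalue is $nh$, so $C_n\ge n$.

Our standard semiclassical setting is the following.

**(H)** $P=p_h^w$, where $p_h\sim p+hp_1+\cdots$ is real and lies in the class $S(1)$ of symbols with all derivatives bounded. Moreover $E<E_0<\liminf_{|z|\to\infty}p(z)$.

The usual semibounded $h$-admissible operators, including $-h^2\Delta+V$, reduce to (H) by the functional calculus of [HR]. One replaces $P$ by $f(P)$, where $f$ is smooth and nondecreasing, equals the identity up to $E_0$, and becomes constant slightly above $E_0$. This changes nothing below $E_0$.

**Corollary 2.** *The inequalities $W_p(E-\varepsilon)\le N(P,E)\le W_p(E+\varepsilon)$ hold in each of the following cases.*

(a) *$P=-h^2\Delta+V$, where $\nabla V$ is $M$-Lipschitz, and $\varepsilon=C_n\sqrt M\,h$. Here $E$ and $h$ are arbitrary.*

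(b) *$P=\sum_{|\gamma|,|\delta|\le k}(hD)^\gamma c_{\gamma\delta}(x)(hD)^\delta$ is uniformly elliptic, with real symmetric coefficients in $W^{2,\infty}$, and $\varepsilon=Ch$. Here $E$ is bounded and $h$ is small.*

(c) *$P$ is as in (H), and $\varepsilon=Ch$, uniformly in $E$.*

(d) *$P=T_p$ with $p$ continuous, and $\varepsilon=C_n\sup_{z,\,|y|\le\sqrt h}|p(z+y)+p(z-y)-2p(z)|$ is positive and finite.*

Part (b) bounds the left side of (1) by $(2\pi h)^{-n}|\{|p-E|\le Ch\}|$. It therefore implies (1), in every dimension and with less regularity.

### 1.3. The trace formula

At a critical point $z$ of $p$, let $F_z=J\nabla^2p(z)$ and
$$\Lambda(t,z)={\det}^{1/2}\Big(\frac{tF_z/2}{\sinh(tF_z/2)}\Big),\qquad \Lambda(0,z)=1 .$$

**Theorem 3.** *Assume (H). There is $t_0>0$ such that, for every $\psi\in C_c^\infty(\mathbb R^{2n})$ and uniformly for $|t|\le t_0$,*
$$\operatorname{Tr}\big(e^{itP/h}\psi^w\big)\sim(2\pi h)^{-n}\sum_{j\ge0}h^j\int e^{itp(z)/h}a_j(t,z)\,dz .\tag{3}$$
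*The $a_j$ are smooth and compactly supported in $z$, and $a_0(0,z)=\psi(z)$. At every critical point of $p$,*
$$a_0(t,z)=\psi(z)\,e^{itp_1(z)}\Lambda(t,z).\tag{4}$$
*If $z_0$ is a critical point and $F_{z_0}$ has only real eigenvalues, then any $t_0$ is allowed, provided $\psi$ is supported close enough to $z_0$.*

Thus the phase is exactly $tp(z)$, whatever the singularities of $p$. The factor $\Lambda$ plays the same role as the Jacobian in Kirillov's character formula. The last assertion applies to every local maximum of a potential, and removes the small-time restriction of [C1] for the localized trace.

### 1.4. Analytic symbols

Assume (H). Assume also that $\Sigma=p^{-1}(E)$ is nonempty and that $p$ is real analytic near $\Sigma$. Let $u_j$ be orthonormal eigenfunctions for the eigenvalues $\lambda_j<E_0$, and put $s_j=(\lambda_j-E)/h$.

**Corollary 4.** *There is an integer $D\geq1$ such that, for $\hat\varphi\in C_c^\infty(-t_0,t_0)$,*
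$$\sum_j\varphi(s_j)\sim h^{-n}\sum_{l\ge1}\sum_{k=0}^{2n-1}c_{l,k}(\varphi)\,h^{l/D}|\log h|^k .$$
*An expansion of the same form holds for $\operatorname{Tr}(\varphi((P-E)/h)\psi^w)$, for any $t_0$ and $\psi$ allowed in Theorem 3.*

To describe the leading term for arbitrary $\varphi$ we need some classical data. As recalled in Section 5,
$$v(h):=|\{|p-E|\le h\}|\sim c\,h^\alpha|\log h|^\beta,\qquad c>0,\quad\alpha\in\mathbb Q_{>0},\quad\beta\in\mathbb N_0 .$$
The measures $v(h)^{-1}\mathbf 1_{\{0<\pm(p-E)\le h\}}\,dz$ converge weakly to measures $\nu_\pm$. Their sum $\nu$ is a probability measure on $\Sigma$.

If $z\in\Sigma$ is a local extremum of $p$ (not necessarily strict), let $\pm i\omega_1,\dots,\pm i\omega_r$ be the nonzero eigenvalues of $F_z$, with $\omega_l>0$. At all other points put $r=0$. We shall see that $r\le\alpha$ on $\operatorname{supp}\nu$. Define measures $\mu_z^\pm$ on $\mathbb R$ by
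$$\mu_z^\pm(\varphi)=\Gamma(\alpha+1)\,\omega_1\cdots\omega_r\sum_{k\in\mathbb N_0^r}\int_0^\infty\varphi\Big(p_1(z)\pm\Big[s+\sum_l(k_l+\tfrac12)\omega_l\Big]\Big)\frac{s^{\alpha-r-1}\,ds}{\Gamma(\alpha-r)} .$$
When $r=\alpha$, the measure in $s$ is understood to be $\delta_0$.

**Theorem 5.** *If $v(h)\asymp h$, assume that the periodic orbits have Liouville measure zero in the regular part of $\Sigma$. Otherwise make no dynamical assumption. Then for every continuous, rapidly decreasing $\varphi$ and every $h$-independent $\psi\in S(1)$,*
$$\lim_{h\to0}\frac{(2\pi h)^n}{v(h)}\sum_j\varphi(s_j)\langle\psi^wu_j,u_j\rangle=\sum_\pm\int_\Sigma\psi(z)\,\mu_z^\pm(\varphi)\,d\nu_\pm(z).$$

Taking $\psi=1$ gives the distribution of the eigenvalues. General $\psi$ shows where the eigenfunctions concentrate.

**Corollary 6 (two-term Weyl law).** *If $v(h)/h\to\infty$, then for every $s\in\mathbb R$,*
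$$N(P,E+sh)=(2\pi h)^{-n}\Big(|\{p+hp_1<E+sh\}|+o(v(h))\Big).$$

Hence, if $p_1=0$, the Weyl remainder at any analytic level is $O(h^{1-n})+o(h^{-n}v(h))$.

**Example.** Let $n=2$, $E=0$ and $V=(f_1f_2)^2$, where $f_1,f_2$ are the quadratic equations of two circles that cross transversally. Then $\alpha=3/2$ and $\beta=1$. The measure $\nu$ is carried by the two crossings, where $r=0$. So for $s>0$ the number of eigenvalues below $sh$ is asymptotic to $c\,s^{3/2}h^{-1/2}|\log h|$, and almost all of their eigenfunctions concentrate at the crossings.

## 2. A remainder estimate with tails

In this section $h=1$ and $G=G_1$. Let $\tau_z$ be the phase-space translations, and put $\phi=\pi^{-n/4}e^{-|x|^2/2}$ and $\phi_z=\tau_z\phi$. We use the following standard facts [Fo].

- The map $\mathcal Bu(z)=(2\pi)^{-n/2}\langle u,\phi_z\rangle$ is an isometry into $L^2(\mathbb R^{2n})$, and $T_p=\mathcal B^*p\,\mathcal B$.
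- The kernel of $\Pi=\mathcal B\mathcal B^*$ has modulus $(2\pi)^{-n}e^{-|z-w|^2/4}$.
- $\langle a^w\phi_z,\phi_z\rangle=(a*G)(z)$.

**Lemma 7.** *Let $\nabla q$ be $A$-Lipschitz, with $A\ge1$.*

(i) *If $|\nabla q(z)|^2\ge2A|q(z)|>0$, then $q$ has a zero within distance $2|q(z)|/|\nabla q(z)|$ of $z$. This distance is at most $\min(|\nabla q(z)|/A,\ |2q(z)|^{1/2})$.*

(ii) *If $L>0$, $|q(w)|\le L/2$ and $R\ge1$, then*
$$|\{|q|\le L\}\cap B(w,R\sqrt L)|\asymp\Theta(w,L):=L^n\min\big(1,\sqrt L/|\nabla q(w)|\big),$$
*with constants depending only on $n,A,R$.*

*Proof.* For (i), apply Taylor's formula along the line through $z$ in the direction of $\nabla q(z)$. For (ii), Taylor's formula shows that the set contains
$$\{z:\ |z-w|^2\le L/(2A),\ |\nabla q(w)\cdot(z-w)|\le L/4\},$$
and that it lies in the slab $|\nabla q(w)\cdot(z-w)|\le(2+AR^2)L$. ∎

In the next two lemmas $a$ is real and smooth, with $|\partial^\gamma a|\le A_\gamma$ for $|\gamma|\ge2$. Bounds depend on $a$ only through the $A_\gamma$. We say that a family of vectors is *centred at* $w$ if it has the form $\tau_wu$, with $u$ in a bounded subset of $\mathcal S(\mathbb R^n)$. Vectors centred at $w$ and $w'$ have inner product $O(\langle w-w'\rangle^{-\infty})$.

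**Lemma 8** (see [Ta]). *The operator $a^w$ is essentially self-adjoint on $\mathcal S$. If $u$ is centred at $0$ and $|t|\le1$, then $e^{-ita^w}u$ is centred at $z_t=\Phi_t(0)$, where $\Phi_t$ is the flow of $a$.*

*Proof.* Essential self-adjointness and invariance of $\mathcal S$ follow from the commutator theorem, with the harmonic oscillator and its powers as comparison operators. Up to a phase, $u_t=\tau_{z_t}^*e^{-ita^w}u$ solves $i\partial_tu_t=r_t^wu_t$, where
$$r_t(w)=a(z_t+w)-a(z_t)-\nabla a(z_t)\cdot w .$$
Derivatives of $r_t$ of order at least two are bounded. First derivatives have the form $\sum w_jb_j(w)$, with $b_j$ bounded in $S(1)$. Put $Z=(x,D)$. The Calderón–Vaillancourt theorem gives
$$\|[Z^\gamma,r_t^w]u\|\le C\sum_{|\delta|\le|\gamma|}\|Z^\delta u\|.$$
Gronwall's inequality now bounds every $\|Z^\gamma u_t\|$. ∎

The next lemma is a pointwise Weyl law in phase space. The gain $\ell^{-1}$ is essential, because $\nabla a$ is unbounded.

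**Lemma 9.** *There is $t_1>0$ with the following property. Suppose $f'\in\mathcal S(\mathbb R)$ and $\operatorname{supp}\widehat{f'}\subset[-t_1,t_1]$. Put $\ell(z)=\langle\nabla a(z)\rangle$. Then for all $k$ and $z$,*
$$\big|\langle f(a^w)\phi_z,\phi_z\rangle-(f(a)*G)(z)\big|\le C_{k,f}\,\ell(z)^{-1}\langle a(z)/\ell(z)\rangle^{-k}.$$

*Proof.* Translate so that $z=0$. Write $a(w)=a(0)+g\cdot w+r(w)$ with $g=\nabla a(0)$. Put $H_0=(g\cdot w)^w$ and $H=H_0+r^w$. Define
$$U_1(t)=\langle e^{itH}\phi,\phi\rangle,\qquad U_2(t)=\int e^{it(g\cdot w+r(w))}G(w)\,dw .$$
If $r$ is replaced by $0$, both become $U_0(t)=e^{-t^2|g|^2/4}$. We claim that $b_i=(U_i-U_0)/t$ satisfies
$$|b_i^{(k)}(t)|\le C_k\,\ell^k\langle tg\rangle^{-2}\qquad(|t|\le t_1,\ i=1,2).\tag{5}$$

First,
$$b_2(t)=i\int_0^1\!\!\int e^{itg\cdot w}e^{i\sigma tr(w)}r(w)G(w)\,dw\,d\sigma .$$
Hence $\ell^{-k}b_2^{(k)}(t)$ is the Fourier transform, evaluated at $-tg$, of a function in a bounded subset of $\mathcal S(\mathbb R^{2n})$. This proves (5) for $i=2$.

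Next, Duhamel's formula gives
$$b_1(t)=i\int_0^1\big\langle r^we^{i\sigma tH_0}\phi,\ e^{-i(1-\sigma)tH}\phi\big\rangle\,d\sigma .$$
So $\ell^{-k}b_1^{(k)}(t)$ is a bounded combination of the terms
$$\big\langle r^we^{i\sigma tH_0}u_1,\ e^{-i(1-\sigma)tH}u_2\big\rangle,\qquad u_1=(H_0/\ell)^j\phi,\quad u_2=(H/\ell)^{k-j}\phi .$$
Both $u_1$ and $u_2$ are centred at $0$. The first vector in the inner product is $\langle tg\rangle^2$ times a vector centred at $-\sigma tJg$. By Lemma 8, the second is centred at
$$\Phi_{(1-\sigma)t}(0)=(1-\sigma)tJg+O(t^2|g|).$$
For $t_1$ small, the two centres are at least $|tg|/2$ apart. This proves (5) for $i=1$.

Finally,
$$f(s)=f(0)+\frac1{2\pi i}\int\widehat{f'}(t)\,\frac{e^{its}-1}{t}\,dt.\tag{6}$$
The difference to be estimated is therefore $(2\pi i)^{-1}\int e^{ita(0)}\widehat{f'}(t)(b_1-b_2)(t)\,dt$. By (5), the $k$-th derivative of $\widehat{f'}(b_1-b_2)$ has $L^1$ norm $O(\ell^{k-1})$. Integration by parts finishes the proof. ∎

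**Proposition 10.** *Let $\nabla q$ be $A$-Lipschitz. For all $s$ and $k$, each of the numbers $N(T_q,s)$ and $W_q(s)$ is at most the other plus*
$$C(n,A,k)\int\langle q(z)-s\rangle^{-k}dz .$$

*Proof.* Take $s=0$, $A\geq1$ and $a=q*G$. The derivatives of $a$ of order at least two are bounded in terms of $n$ and $A$, and $|a-q|\le C$. So it suffices to prove the statement for $N(a^w,0)$, $W_a(0)$ and $\int\langle a\rangle^{-k}$.

Let $\theta=\mathbf 1_{(-\infty,0)}$. Choose $\rho\ge0$ with $\int\rho=1$ and $\hat\rho\in C_c^\infty(-t_1,t_1)$. Put
$$e(s)=\int_{|y|\ge|s|-1}\rho(y)\,dy,\qquad c=\int_{-1}^1\rho>0 .$$
Then $|\theta*\rho-\theta|(s)\le\int_{|y|\ge|s|}\rho\le c^{-1}(e*\rho)(s)$. Hence the functions $f_\pm=(\theta\pm e/c)*\rho$ satisfy $f_-\le\theta\le f_+$, and $f_\pm-\theta$ decrease rapidly.

Now $N(a^w,0)=(2\pi)^{-n}\int\langle\theta(a^w)\phi_z,\phi_z\rangle\,dz$ and $W_a(0)=(2\pi)^{-n}\int\theta(a)*G\,dz$. By Lemma 9 for $f_\pm$, the two integrands differ by at most
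$$C\,\langle a\rangle^{-k}*G+C\,\ell^{-1}\langle a/\ell\rangle^{-k'},\qquad k'=2k+2n+1 .$$
It remains to bound the integral of the last term by $C\int\langle a\rangle^{-k}$.

Where $|\nabla a|^2\le2A|a|$ we have $\langle a/\ell\rangle^2\ge c\langle a\rangle$, and the bound is pointwise. At any other point $z$, Lemma 7(i) gives a zero $w$ of $a$ with $|z-w|\le3\langle a(z)/\ell(z)\rangle$ and $|\nabla a(w)|\le2\ell(z)$. Lemma 7(ii) with $L=1$ then gives
$$\ell(z)^{-1}\langle a(z)/\ell(z)\rangle^{-2n-1}\le C\int\langle a(y)\rangle^{-k}\langle z-y\rangle^{-2n-1}dy .$$
Integrate in $z$. ∎

## 3. Proof of Theorem 1 and Corollary 2

Proposition 10 does not imply (2) directly. Its constant is large, and its error may be dominated by a region of enormous volume on which $|q-s|$ is large but bounded. We first treat symbols for which this cannot happen, and then reduce to them. We keep $h=1$.

**Lemma 11.** *Let $\nabla q$ be $A$-Lipschitz. Suppose that $Z=\{|q|\le1\}$ is nonempty and that*
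$$\operatorname{dist}(z,Z)^2\le A(1+|q(z)|)\quad\text{for all }z.\tag{7}$$
*Then there is $K=K(n,A)\ge2$ such that $N(T_q,-2K)\le W_q(2K)$. If $Z$ is bounded, then also $W_q(-K)\le N(T_q,2K)$.*

*Proof.* Put $v_q(L)=|\{|q|\le L\}|$, and let $L\ge K\ge2$. Choose a maximal $2\sqrt L$-separated set $\{w_i\}\subset Z$. By (7), the balls $B(w_i,R\sqrt L)$ cover $\{|q|\le L\}$ for some $R=R(A)$. The balls $B(w_i,\sqrt K)$ are disjoint. Since $\Theta(w,L)\le(L/K)^{n+1}\Theta(w,K)$, Lemma 7(ii) gives
$$v_q(L)\le C(L/K)^{n+1}v_q(K).$$
Summing over dyadic ranges of $|q|$, we get
$$\int_{-2K}^{2K}\!\int\langle q-s\rangle^{-n-2}\,dz\,ds\le C\int\langle q/K\rangle^{-n-2}dz\le C\,v_q(K),$$
with $C$ independent of $K$.

The mean of the error in Proposition 10 over $s\in(-2K,-K)$, or over $s\in(K,2K)$, is thus at most $CK^{-1}v_q(K)$. Fix $K$ so large that this is at most $(2\pi)^{-n}v_q(K)$. Monotonicity in $s$ gives
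$$N(T_q,-2K)\le W_q(-K)+(2\pi)^{-n}v_q(K)\le W_q(2K),$$
$$W_q(-K)+(2\pi)^{-n}v_q(K)\le N(T_q,2K)+(2\pi)^{-n}v_q(K).$$
If $Z$ is bounded, then $v_q(K)$ is finite by (7), and it can be cancelled. ∎

Now let $\nabla p$ be $1$-Lipschitz, and suppose $Z=\{|p|\le1\}$ is nonempty. Until the end of the proof of Theorem 1, constants depend only on $n$. Define the closed sets
$$S_\pm=\{\pm p\le1+\tfrac12|\nabla p|^2\}.$$
Let $d_\pm$ be the square of the regularized distance to $S_\pm$ [St, Ch. VI, §2]. Then $d_\pm\asymp\operatorname{dist}(\cdot,S_\pm)^2$. Off $S_\pm$ we have $|\nabla d_\pm|\le C\operatorname{dist}(\cdot,S_\pm)$ and $|\nabla^2d_\pm|\le C$. Hence $\nabla d_\pm$ is $C$-Lipschitz on $\mathbb R^{2n}$. Set
$$q=p+d_+-d_- .$$
Then $q=p$ on $Z$, $q=p+d_+$ on $\{p>1\}$, and $q=p-d_-$ on $\{p<-1\}$. In particular $\{|q|\le1\}=Z$.

The function $q$ satisfies (7). By symmetry it suffices to check this when $p(z)>1$. Let $y$ be a nearest point of $S_+$ to $z$, and put $\delta=|z-y|$. Either $\delta=0$ or $|\nabla p(z)|^2<2p(z)$. In both cases $p(y)\le2p(z)+\delta^2$. If $p(y)\le1$, the segment $[z,y]$ meets $Z$. Otherwise Lemma 7(i), applied to $p-1$, gives $\operatorname{dist}(y,Z)^2\le2p(y)$. Thus
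$$\operatorname{dist}(z,Z)^2\le C(p(z)+\delta^2)\le Cq(z).$$

Although $q-p$ may be unbounded, the next lemma lets us compare the two counting functions at bounded energies. The weight $m$ in its proof is a variant of the one used in proofs of the sharp Gårding inequality.

**Lemma 12.** *There is a Lipschitz function $\chi$ with $0\le\chi\le1$ and $\chi=1$ on $\{p\le0\}$, such that*
$$T_\chi T_{p+d_+}T_\chi\le T_p+C\quad\text{as forms on }\mathcal S.$$

*Proof.* Put
$$\chi=\Big(1-\frac{p_+}{1+|\nabla p|^2/2}\Big)_+,\qquad m=(1+|p|+|\nabla p|^2)^{1/2}.$$
The operator $T_\chi$ preserves $\mathcal S$, because its Weyl symbol lies in $S(1)$. The weight $m\ge1$ is Lipschitz, so $m(z)/m(w)\le C\langle z-w\rangle$. Direct differentiation gives $|\nabla\chi|\le C/m$. It also gives $|\nabla f|\le Cm$ for $f=p$ and for $f=\chi p$.

The kernels of $[f,\Pi]m^{-1}$ and $m[\chi,\Pi]$ are therefore bounded by $C\langle z-w\rangle^2e^{-|z-w|^2/4}$. By Schur's test both operators are bounded. The identity
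$$T_fT_\chi-T_{f\chi}=\mathcal B^*[f,\Pi][\chi,\Pi]\mathcal B\tag{8}$$
and its adjoint now give $T_\chi T_pT_\chi=T_{\chi^2p}+O(1)$. Since $\chi^2p\le p$, we obtain $T_\chi T_pT_\chi\le T_p+C$.

Finally, $\chi$ vanishes off $S_+$. So the kernel of $d_+^{1/2}\Pi\chi$ is bounded by $C|z-w|e^{-|z-w|^2/4}$, and hence $T_\chi T_{d_+}T_\chi\le C$. ∎

**Proof of Theorem 1.** Replacing $p(z)$ by $p(\sqrt h\,z)/(Mh)$, we may assume $h=M=1$. Since we may also add constants to $p$, it suffices to prove
$$N(T_p,-C)\le W_p(C),\qquad W_p(-C)\le N(T_p,C).$$
If $Z$ is empty, then $p>1$ everywhere or $p<-1$ everywhere, and both inequalities are clear. Otherwise take $q$ as above and $K$ as in Lemma 11. Since $\mathcal S$ is a core, $N(T_p,s)$ is the supremum of the dimensions of the subspaces of $\mathcal S$ on which $T_p-s$ is negative definite. The same holds for $T_q$.

*Upper bound.* Since $q\le p+d_+$, Lemma 12 gives $T_\chi(T_q+2K)T_\chi\le T_p+C+2K$. Hence
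$$N(T_p,-C-2K)\le N(T_q,-2K)\le W_q(2K)\le W_p(2K).$$

*Lower bound.* Suppose first that $\{p\le1\}$ is unbounded. On this set $\langle T_p\phi_z,\phi_z\rangle\le1+n$. Also $\phi_z\to0$ weakly as $z\to\infty$. So we can choose points $z_j$ in this set, one after another, such that the matrix $\langle(T_p-n-2)\phi_{z_i},\phi_{z_j}\rangle$ has off-diagonal entries of size at most $4^{-i-j}$. Its diagonal entries are at most $-1$. Thus $N(T_p,n+2)=\infty$, and there is nothing to prove.

Suppose now that $\{p\le1\}$ is bounded. Apply Lemma 12 to $-p$. Since $q\ge p-d_-$, we obtain $\chi'$, equal to $1$ outside a compact set, with
$$T_{\chi'}(T_q-2K)T_{\chi'}\ge T_p-C-2K .$$
The operator $T_{\chi'}$ is injective. Indeed, $\int\chi'|\mathcal Bu|^2=0$ forces the real-analytic function $\mathcal Bu$ to vanish. Moreover $1-T_{\chi'}$ is compact and maps $L^2$ to $\mathcal S$. So $T_{\chi'}$ is a bijection of $\mathcal S$, and
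$$N(T_p,C+2K)\ge N(T_q,2K)\ge W_q(-K)\ge W_p(-K).\qquad∎$$

**Proof of Corollary 2.** Changing the operator by $\delta$ in norm, or the symbol by $\delta$ uniformly, increases the shift by at most $\delta$.

(a) The substitution $x=M^{-1/4}y$ turns the symbol into $\sqrt M|\eta|^2+V(M^{-1/4}y)$. Its Hessian is bounded by $2\sqrt M$, and its Weyl and anti-Wick quantizations differ by $O(\sqrt M\,h)$ in norm.

(b) We have $N(P,E)=N(B,0)$ for the bounded operator $B=\langle hD\rangle^{-k}(P-E)\langle hD\rangle^{-k}$. It is a sum of products of operators $f(x)$ and $f(hD)$ with $f\in W^{2,\infty}$. Each such factor equals $T_f+O(h)$. By (8) and scaling, $T_fT_g=T_{fg}+O(h)$ for bounded Lipschitz $f,g$. Hence $B=T_b+O(h)$ with $b=(p-E)\langle\xi\rangle^{-2k}\in W^{2,\infty}$. Theorem 1 gives $W_b(-Ch)\le N(P,E)\le W_b(Ch)$. By ellipticity, $\xi$ is bounded on $\{b<Ch\}$ for small $h$, and the claim follows.

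(c) Here $P=T_p+O(h)$.

(d) Write the supremum in (d) as $\omega$. Let $q$ be the convolution of $p$ with an even mollifier supported in $B(0,\sqrt h)$. The second derivatives of the mollifier are even and have integral zero. So $|p-q|\le\omega$ and $|\nabla^2q|\le C\omega/h$. Apply Theorem 1 to $q$. ∎

## 4. Proof of Theorem 3

We use Moser's deformation method, with time as the deformation parameter.

**Step 1: two nondegeneracy conditions.** We need the following for $|t|\le t_0$:

1. The map $(y,\eta)\mapsto(\pi_x\Phi_{-t}(y,\eta),\eta)$ is a diffeomorphism onto its image.
2. The matrix $Y_t=\int_0^1d\Phi_{-st}(y,\eta)\,ds$ is invertible.

For small $t_0$ both hold on all of $\mathbb R^{2n}$, and the map in 1 is onto, because $\nabla^2p$ is bounded.

Suppose instead that $z_0$ is critical and $F=F_{z_0}$ has real spectrum. Then $F$ has an invariant Lagrangian subspace. Indeed, an invariant isotropic subspace $I$ that is not Lagrangian can be enlarged by an eigenvector of $F$ on $I^\perp/I$. A linear symplectic change of variables acts on Weyl operators by unitary conjugation, so we may assume this subspace is $\{x=0\}$. Then $e^{-tF}$ is block triangular, with invertible diagonal blocks. Also $\int_0^1e^{-stF}ds$ has positive eigenvalues. So, for any given $t_0$, both conditions hold in a neighbourhood of $z_0$. In this case everything below takes place near $z_0$.

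**Step 2: the WKB formula.** By condition 1, the problem
$$\partial_tS=p(x,\partial_xS),\qquad S(0,x,\eta)=x\cdot\eta$$
has a smooth solution. For $z=(x,\eta)$, let $\gamma(s)=(x(s),\xi(s))=\Phi_{-s}(\gamma(0))$ be the trajectory from $\gamma(0)=(\partial_\eta S,\eta)$ to $\gamma(t)=(x,\partial_xS)$. Define the smooth function $\sigma_t$ by $S-x\cdot\eta=t\sigma_t(z)$. Thus $\sigma_0=p$.

The standard WKB construction [DS, Ch. 10] is valid as long as $S$ exists. It gives
$$\operatorname{Tr}(e^{itP/h}\psi^w)\sim(2\pi h)^{-n}\sum_jh^j\int e^{it\sigma_t(z)/h}b_j(t,z)\,dz.\tag{9}$$
The $b_j$ are smooth and are supported where $\gamma(0)\in\operatorname{supp}\psi$. The first one is
$$b_0=\psi(\gamma(0))\,(\det S_{x\eta})^{1/2}\exp\Big(i\int_0^tp_1(\gamma(s))\,ds\Big).$$

**Step 3: $\partial_t\sigma_t$ is quadratic in $\nabla\sigma_t$.** By the definition of $\gamma$,
$$\gamma(t)-\gamma(0)=-tJ\nabla\sigma_t(z).\tag{10}$$
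Since $\dot\gamma(s)=d\Phi_{-s}(\gamma(0))\dot\gamma(0)$, the left side equals $tY_t\dot\gamma(0)$. Hence
$$\dot\gamma(s)=-d\Phi_{-s}(\gamma(0))\,Y_t^{-1}J\nabla\sigma_t(z).\tag{11}$$
Integrating the Hamilton–Jacobi equation along $\gamma$ gives
$$t\sigma_t(z)=t\,p(\gamma(0))+\int_0^t(\xi(s)-\xi(0))\cdot\dot x(s)\,ds .$$
The same equation says that $\partial_t(t\sigma_t)=p(\gamma(t))=p(\gamma(0))$. Comparing the two, we find
$$\partial_t\sigma_t(z)=-\iint_{0<s'<s<1}\dot\xi(ts')\cdot\dot x(ts)\,ds'\,ds=-Q_t\nabla\sigma_t\cdot\nabla\sigma_t .$$
Here $Q_t(z)$ is the smooth symmetric matrix obtained by inserting (11).

**Step 4: straightening the phase.** Let $\kappa_t$ be the flow of the time-dependent vector field $Q_t\nabla\sigma_t$, with $\kappa_0=\mathrm{id}$. It exists for $|t|\le t_0$: in the global case the field is bounded, and in the local case it vanishes at $z_0$. By Step 3,
$$\sigma_t\circ\kappa_t=p .$$
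Changing variables in (9) gives (3), with $a_j=(b_j\circ\kappa_t)\det d\kappa_t$. In the local case we take $\operatorname{supp}\psi$ so small that each $b_j(t,\cdot)$ is supported in the range of $\kappa_t$. Clearly $a_0(0,\cdot)=\psi$.

**Step 5: the amplitude at a critical point.** If $dp(z)=0$, then $\gamma\equiv z$. So $\nabla\sigma_t(z)=0$ and $\kappa_t(z)=z$. Therefore
$$a_0(t,z)=\psi(z)e^{itp_1(z)}\Lambda_1,\qquad \Lambda_1=(\det S_{x\eta})^{1/2}\det d\kappa_t(z)>0 .$$
At $z$, the matrices $S_{x\eta}$, $\nabla^2\sigma_t$ and $Q_t$ are continuous functions of $(t,F_z)$ alone. So is $d\kappa_t$, which solves $\partial_td\kappa_t=Q_t\nabla^2\sigma_t\,d\kappa_t$. By density, it suffices to compute $\Lambda_1$ when $p$ is a nondegenerate quadratic form, with Hamilton matrix $F$.

In that case $\sigma_t\circ\kappa_t=p$ gives $(\det d\kappa_t)^2\det\nabla^2\sigma_t=\det F$. Differentiating (10) in $z$ gives
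$$t^{2n}\det\nabla^2\sigma_t=\det(e^{-tF}-1)\det S_{x\eta}.$$
Hence $\Lambda_1^2=\det(tF)/\det(e^{-tF}-1)$. Since $\operatorname{tr}F=0$, this equals $\Lambda^2$. This proves (4). ∎

## 5. Analytic symbols

### 5.1. Fibre integrals

Since $\Sigma$ is compact and $p$ is analytic near it, $p-E$ does not vanish on any open set. We use the following consequence of resolution of singularities ([Je]; see also [AGV, Ch. 7]).

*For $u\in C_c^\infty$, the push-forward of $u\,dz$ under $p-E$ has a density near $0$, with expansions*
$$\sum_{l\ge1}\sum_{k=0}^{2n-1}A^\pm_{l,k}(u)\,|s|^{l/D-1}\big|\log|s|\big|^k\qquad(s\to0^\pm).\tag{12}$$
*The $A_{l,k}^\pm$ are distributions, and the remainders are uniform for $u$ in bounded subsets of $C_c^\infty$.*

This gives the stated asymptotics of $v(h)$. The quotient $v(h)^{-1}\int_{0<\pm(p-E)\le h}u\,dz$ is a ratio of two expansions of this type. It is bounded by $\sup|u|$, so it converges. This defines $\nu_\pm$.

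Moreover $v(sh)/v(h)\to s^\alpha$, and $v(sh)\le Cs^\alpha v(h)$ for $1\le s\le c/h$. Consequently
$$\frac1{v(h)}\int\Psi\Big(\frac{p(z)-E}h,z\Big)dz\longrightarrow\sum_\pm\int_\Sigma\int_0^\infty\Psi(\pm s,z)\,\alpha s^{\alpha-1}ds\,d\nu_\pm(z)\tag{13}$$
whenever $\Psi$ is continuous, compactly supported in $z$ and rapidly decreasing in $s$.

**Proof of Corollary 4.** By Theorem 3 and Fourier inversion,
$$\operatorname{Tr}\Big(\varphi\Big(\frac{P-E}h\Big)\psi^w\Big)\sim(2\pi h)^{-n}\sum_jh^j\int\Psi_j\Big(\frac{p(z)-E}h,z\Big)dz,\tag{14}$$
where $\Psi_j(s,z)=(2\pi)^{-1}\int e^{its}\hat\varphi(t)a_j(t,z)\,dt$. These functions are Schwartz in $s$, and smooth and compactly supported in $z$. Apply (12) to $u=\Psi_j(s,\cdot)$ at the level $hs$, and integrate in $s$. This gives the expansion of the localized trace.

If $\psi=1$ near $\{p\le E_0\}$, then $\psi^wu_j=u_j+O(h^\infty)$ by ellipticity. There are $O(h^{-n})$ such $u_j$. So the left side of (14) equals $\sum_j\varphi(s_j)+O(h^\infty)$. ∎

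### 5.2. Where $\nu$ lives

**Lemma 13.** *For $\nu$-almost every $z\in\Sigma$, one of the following holds:*

- (E) *$z$ is a local extremum of $p$;*
- (R) *$z$ is a regular point;*
- (N) *$z$ is critical, and its Hessian has rank at most $1$;*
- (X) *$p-E=y_1y_2$ in suitable local coordinates centred at $z$.*

*Near a point of type (R) or (X), either $\nu=0$, or else $\alpha=1$ and $\nu_+=\nu_-$. On the regular set, $\nu$ is a multiple of Liouville measure, and it vanishes unless $v(h)\asymp h$. At points of type (N) or (X), the spectrum of $F_z$ is real. At points of type (N), $\Lambda\equiv1$. Finally, $r\le\alpha$ on $\operatorname{supp}\nu$, and $r=0$ there if $v(h)/h\to\infty$.*

*Proof.* Consider a critical point in $\Sigma$ that is not an extremum and whose Hessian has rank at least $2$. The Lipschitz function $p-E$ changes sign along an open family of parallel segments, so $v(h)\ge ch$. The analytic Morse lemma with parameters gives local coordinates in which
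$$p-E=\pm y_1^2\pm y_2^2+g(y'),\qquad |g|\le\tfrac12 .$$
If $g\equiv0$, the signs are opposite and the point is of type (X).

Suppose $g\not\equiv0$. The nearby critical points in $\Sigma$ lie in $\{g=0\}$. The push-forward of area on a square under $\pm y_1^2\pm y_2^2$ has density at most $C(1+|\log|s||)$. The mean of $|\log|s-g||$ over $|s|\le h$ is at most $C+|\log|g||$. So for any open neighbourhood $O$ of $\{g=0\}$ we have, within the chart,
$$|\{|p-E|\le h,\ y'\in O\}|\le Ch\int_O\big(1+|\log|g||\big)\,dy' .$$
Since $g$ is analytic, $\log|g|$ is locally integrable. Shrinking $O$ shows that these critical points form a $\nu$-null set. This proves the classification.

Near a point of type (R), $\int_{0<\pm(p-E)\le h}u\,dz=c(u)h+O(h^2)$, where $c$ is Liouville measure. Near a point of type (X), the integral equals $c(u)h|\log h|+O(h)$ for some measure $c$. In both cases $c$ does not depend on the sign. This gives the assertions about $\nu_\pm$.

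In cases (N) and (X), the Hessian form is a product of two real linear forms $l_1,l_2$. The eigenvalues of $F_z$ are then real multiples of the Poisson bracket $\{l_1,l_2\}$. In case (N) this bracket is zero.

At an extremum, the Hessian is semidefinite of rank at least $2r$. So the local contribution to $v(h)$ is $O(h^r)$, which gives the last assertion. ∎

### 5.3. Proof of Theorem 5

**Step 1: compactness.** Let $\mathcal B$ now denote the coherent-state transform with parameter $h$. Define positive measures on $\mathbb R\times\mathbb R^{2n}$ by
$$\mathfrak m_h=\frac{(2\pi h)^n}{v(h)}\sum_j\delta_{s_j}\otimes|\mathcal Bu_j|^2dz,\qquad \mathfrak m_*=\sum_\pm\int\mu_z^\pm\otimes\delta_z\,d\nu_\pm(z).$$
Both give mass at most $CR^\alpha$ to $\{|s|\le R\}$, for $R\ge1$. For $\mathfrak m_h$ this follows from Corollary 2(c) when $R\le c/h$. For larger $R$ it follows from the bound $C/v(h)$ on the total mass. For $\mathfrak m_*$ it follows from $\omega\,\#\{k\geq 0:(k+\frac12)\omega\le R\}\le2R$.

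We also have $\int(p-E)^2|\mathcal Bu_j|^2dz=h^2s_j^2+O(h)$. So every sequence $h\to0$ has a subsequence along which $\mathfrak m_h$ converges to a measure $\mathfrak m$ on $\mathbb R\times\Sigma$. The convergence holds against all $\varphi\otimes\psi$ as in the theorem. Since $\psi^w=T_\psi+O(h)$, it suffices to prove that $\mathfrak m=\mathfrak m_*$.

**Step 2: the times covered by Theorem 3.** We claim that
$$\mathfrak m(\varphi\otimes\psi)=\mathfrak m_*(\varphi\otimes\psi)\tag{15}$$
whenever $\hat\varphi\in C_c^\infty(-t_0,t_0)$, with $t_0$ and $\psi$ allowed in Theorem 3. By (14), the left side of (15) equals the right side of (13) with $\Psi=\Psi_0$. We evaluate it on each type of point.

At points of type (R) or (X), Lemma 13 shows that only $\int\Psi_0(s,z)\,ds=\hat\varphi(0)\psi(z)$ matters. Both sides of (15) then have density $\frac12\hat\varphi(0)\psi(z)$ with respect to $\nu$.

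At points of type (N), formula (4) gives $\Psi_0(s,z)=\psi(z)\varphi(s+p_1(z))$, as required.

Near a minimum, $\nu_-=0$. At a minimum, $\Lambda(t,z)=\prod_l\frac{\omega_lt/2}{\sin(\omega_lt/2)}$. Summing geometric series gives, for $\operatorname{Im}t>0$,
$$\int e^{its}d\mu_z^+(s)=\Gamma(\alpha+1)(-it)^{-\alpha}e^{itp_1(z)}\Lambda(t,z)=e^{itp_1(z)}\Lambda(t,z)\int_0^\infty e^{its}\alpha s^{\alpha-1}ds .$$
Taking boundary values on $(-t_0,t_0)$ and using (4) gives the required identity. Maxima are symmetric. This proves (15).

**Step 3: absolute continuity.** There is a strictly positive $\varphi$ whose Fourier transform has arbitrarily small support, for instance $\rho*e^{-s^2}$ with $\rho$ as in Section 2. For this $\varphi$, (15) holds for all $\psi\in C_c^\infty$. So $\nu(B)=0$ implies $\mathfrak m(\mathbb R\times B)=0$.

**Step 4: all times.** Fix any $\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb R)$. The functional $\Delta(\psi)=(\mathfrak m-\mathfrak m_*)(\varphi\otimes\psi)$ is a finite complex measure on $\Sigma$. By Step 3 it is absolutely continuous with respect to $\nu$. By Lemma 13 and the hypothesis, the regular periodic points form a $\nu$-null set. It therefore suffices to show that $\Delta$ vanishes near each point $z_0$ of the following three kinds.

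*Points of type (N) or (X).* Theorem 3 allows any $t_0$, so (15) applies.

*Regular nonperiodic points.* We argue as in [DG, PR]. By (15) we may assume that $\hat\varphi$ vanishes near $0$. Choose a neighbourhood $U$ of $z_0$, free of critical points, with $\Phi_t(\overline U)\cap \overline U=\emptyset$ for $t\in\operatorname{supp}\hat\varphi$. For $\psi\in C_c^\infty(U)$, Egorov's theorem gives $\operatorname{Tr}(e^{itP/h}\psi^w)=O(h^\infty)$ for these $t$. So $\mathfrak m(\varphi\otimes\psi)=0$. Also $\mathfrak m_*(\varphi\otimes\psi)=\frac12\hat\varphi(0)\nu(\psi)=0$.

*Extrema.* Say $z_0$ is a minimum. Take a real $\chi\in C_c^\infty$, equal to $1$ near $z_0$ and supported in the interior of $\{p\ge E\}$. We have $[\chi^w,[\chi^w,P]]=O(h^2)$. Together with the sharp Gårding inequality, this gives
$$hs_j\|\chi^wu_j\|^2=\langle(P-E)\chi^wu_j,\chi^wu_j\rangle+O(h^2)\ge-Ch\|\chi^wu_j\|^2-O(h^2).$$
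So $\|\chi^wu_j\|^2=O(h)$ whenever $s_j\le-C-1$.

It follows that, for $\psi$ supported near $z_0$, the tempered measure $(\mathfrak m-\mathfrak m_*)(\,\cdot\otimes\psi)$ is supported in a half-line. Its Fourier transform is thus the boundary value of a function holomorphic in a half-plane. By (15) this boundary value vanishes on an interval, so it vanishes identically.

Hence $\Delta=0$. Such $\varphi$ are dense in $\mathcal S(\mathbb R)$, and therefore $\mathfrak m=\mathfrak m_*$. ∎

### 5.4. Proof of Corollary 6

Adding a constant to $p_1$, we may take $s=0$. By Lemma 13, $\nu$-almost every point is critical and has $r=0$. Moreover, almost every point either has $\Lambda\equiv1$ or is of type (X).

Let $\theta=\mathbf 1_{(-\infty,0)}$ and $f=\theta*\rho$, where $\int\rho=1$ and $\hat\rho\in C_c^\infty(-t_0,t_0)$. Let $\psi\in C_c^\infty$ equal $1$ near $\{p\le E_0\}$. For $g=\theta-f$ and for $g=f$ we show that
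$$(2\pi h)^n\sum_jg(s_j)-\int g\Big(\frac{p-E}h+p_1\Big)\psi\,dz=o(v(h)).\tag{16}$$
Adding the two cases proves the corollary.

The function $\theta-f$ is rapidly decreasing and is continuous except at $0$. Since $r=0$, Theorem 5 and (13) give the same limit measure on $\mathbb R$ for the two terms of (16). This measure has no atoms. So (16) holds for $\theta-f$.

For $g=f$, we use (6) and the identity $(2\pi h)^n\operatorname{Tr}\psi^w=\int\psi$. Up to $O(h^\infty)$, the left side of (16) equals
$$\frac1{2\pi i}\,\mathrm{p.v.}\!\int\widehat{f'}(t)\,e^{-itE/h}\Big[(2\pi h)^n\operatorname{Tr}(e^{itP/h}\psi^w)-\int e^{itp/h}e^{itp_1}\psi\,dz\Big]\frac{dt}t .$$
Insert the first three terms of (3). The remainder inside the bracket is $O(h^3)$, and its $t$-derivative is $O(h^{-1})$. Its odd part is thus $O(h|t|^{1/2})$, so it contributes $O(h)$. The terms with $j=1,2$ also contribute $O(h)$, because $\mathrm{p.v.}\!\int e^{it\tau}\widehat{f'}a_j\,dt/t$ is bounded uniformly in $\tau$.

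For the leading term, write $a_0-\psi e^{itp_1}=t\,c(t,z)$ with $c$ smooth. By (4), $c(\cdot,z)=0$ at critical points where $\Lambda\equiv1$. Since $\Lambda$ is even in $t$, we have $c(0,z)=0$ at points of type (X), and at such points only $c(0,z)$ enters (13). So by (13) the leading term contributes $o(v(h))$. Since $h=o(v(h))$, (16) follows. ∎
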